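\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\abs}[1]{\left\lvert{#1}\right\rvert}
\newcommand{\PP}{\mathcal P}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The Structure of Oriented Graphs without long Directed Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Thomass\'e conjectured that every oriented graph of minimum out-degree at least $d$ has a directed path of length $2d$. We prove this for all sufficiently large $d$, improving the bound $3d/2$ of Cheng and Keevash. Moreover, for such $d$ we show that there is a directed path of length $2d+1$, unless the graph is a disjoint union of regular tournaments on $2d+1$ vertices.
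\end{abstract}

\section{Introduction}

In 1952 Dirac determined how long a path is forced by a bound on the minimum degree.

\begin{theorem}[Dirac~\cite{Dirac}]
If $G$ is a connected $n$-vertex graph with minimum degree at least $d$, then $G$ contains a path of length $\min\{2d,n-1\}$.
\end{theorem}

The directed problem is less well understood. An \emph{oriented graph} is a digraph without loops, multiple arcs or cycles of length two. All paths and cycles in digraphs are directed, and their length is their number of arcs. Jackson obtained the bound $2d$ when both the in-degrees and the out-degrees are large.

\begin{theorem}[Jackson~\cite{Jackson}]
If every vertex of an oriented graph $D$ has in-degree and out-degree at least $d$, then $D$ contains a path of length $2d$.
\end{theorem}

Thomass\'e conjectured that the condition on the in-degrees can be dropped.

\begin{conjecture}[Thomass\'e, see~\cite{Sullivan,CK}]\label{conj}
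Every oriented graph with minimum out-degree at least $d$ contains a path of length $2d$.
\end{conjecture}

This is the case $g=3$ of his more general conjecture that minimum out-degree $d$ and girth $g$ force a path of length $d(g-1)$, which would imply the Caccetta--H\"aggkvist conjecture. The general statement was disproved by Bai and Manoussakis~\cite{BM} for even $g\geq4$, and by Cheng and Keevash~\cite{CK} for all $g\geq 4$. The case $g=3$ remained open. The best earlier bound that we know of is the following.

\begin{theorem}[Cheng, Keevash~\cite{CK}]\label{CKthm}
Every oriented graph with minimum out-degree at least $d$ contains a path of length at least $3d/2$.
\end{theorem}

The recent proof of the Erd\H{o}s--S\'os conjecture has been adapted to digraphs~\cite{MV,RS}. That argument needs every in-degree to equal the corresponding out-degree, and it gives a path of length $d$ from average out-degree $d$.

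Our starting point is the method of Gy\H{o}ri, Lemons, Salia and Zamora~\cite{GLSZ} for hypergraphs without long Berge cycles. They rearrange a longest semi-path in several ways and collect the vertices that can appear at its free end. By maximality, all hyperedges incident with these vertices are confined to a small part of the path, and their bounds follow by counting. Such rearrangements go back to P\'osa~\cite{Posa}. Cheng and Keevash use one round of them, obtained by entering a cycle at different vertices.

In this paper we collect possible ends in an oriented graph until their out-neighbours are confined to a set of nearly the same size. A directed path cannot be reversed, so we cut a longest cycle into many paths and exchange their final segments, as in the proof of the Gallai--Milgram theorem~\cite{GM}. We then show that the pieces can always be joined again. This proves Conjecture~\ref{conj} for all large $d$ and determines the extremal graphs. The joining step uses the regularity lemma, and the conjecture remains open for the values of $d$ below our threshold.

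\section{Notation and results}

For vertex sets $S$ and $T$ of a digraph, $e(S,T)$ is the number of arcs from $S$ to $T$, and $e(S)$ is the number of arcs inside $S$. We write $v(G)$ for the number of vertices of $G$. A path may consist of a single vertex.

\begin{definition}
Let $A$ be a set of vertices of a digraph $G$. An \emph{$A$-system} is a family of $\abs A$ vertex-disjoint paths whose first vertices form the set $A$. The last vertices of the paths are the \emph{ends} of the system. An \emph{$A$-cover} of $G$ is an $A$-system containing every vertex of $G$.
\end{definition}

\begin{definition}
Let $u$ be an end of an $A$-system, and let $uy$ be an arc such that $y\notin A$ lies on a path of the system not containing $u$. Let $x$ be the predecessor of $y$ on that path. The \emph{rotation} along $uy$ replaces the arc $xy$ by $uy$, and $u$ is its \emph{pivot}. A cover is \emph{derived} from $\PP_0$ if it is obtained from $\PP_0$ by zero or more rotations.
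\end{definition}

A rotation produces an $A$-system on the same vertex set, in which $x$ replaces $u$ as an end. It changes the successor of no vertex other than $u$ and $x$.

Our main result is the following.

\begin{theorem}\label{main}
There is an integer $d_0$ such that the following holds for $d\geq d_0$. If $D$ is an oriented graph with minimum out-degree at least $d$, then $D$ contains a path of length $2d+1$, or $D$ is a disjoint union of regular tournaments on $2d+1$ vertices.
\end{theorem}

\begin{corollary}\label{cor}
Conjecture~\ref{conj} holds for every $d\geq d_0$.
\end{corollary}

\begin{remark}
The length $2d+1$ cannot be increased, even for strongly connected graphs of large order. Take a regular tournament $Y$ on $2d-1$ vertices, a vertex $x$, and an independent set $I$ with $\abs I\geq d$. Add all arcs from $Y$ to $x$, from $x$ to $I$ and from $I$ to $Y$. The minimum out-degree is $d$. A path contains at most two vertices of $I$, so it has at most $2d+2$ vertices.
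\end{remark}

Theorem~\ref{main} follows from two lemmas. The first plays the role of the structural lemma of~\cite{GLSZ}, and it holds for graphs of every order.

\begin{lemma}\label{rotate}
Let $\PP_0$ be an $A$-cover of an oriented graph $G$ with $v(G)<4\abs A$. Then some cover derived from $\PP_0$ has an end of out-degree at most $\frac{v(G)-1}{2}$.
\end{lemma}

The second says that a longest cycle can be cut so that no possible end has an arc leaving the cycle.

\begin{lemma}\label{cut}
There is an integer $d_0$ such that the following holds for $d\geq d_0$. Let $D$ be a strongly connected oriented graph with no path of length $2d+1$, in which every out-degree equals $d$. Let $C$ be a longest cycle of $D$, let $G=D[V(C)]$, and suppose that $v(G)\leq 2d$. Then $G$ has an $A$-cover $\PP_0$ with $\abs A>d/2$ such that every end of every cover derived from $\PP_0$ has out-degree $d$ in $G$.
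\end{lemma}

Section~\ref{proofs} derives the main results from these lemmas, which are proved in Sections~\ref{secrotate} and~\ref{seccut}.

\section{Proof of main results}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $d_0$ from Lemma~\ref{cut}, and suppose that $D$ has no path of length $2d+1$. Fix a vertex $v$. Delete arcs until every out-degree equals $d$. In the resulting graph, let $D'$ be a strong component which can be reached from $v$ and which no arc leaves. Every out-degree in $D'$ equals $d$. Let $C$ be a longest cycle of $D'$.

Suppose that $C$ has at most $2d$ vertices. Then the cover given by Lemma~\ref{cut} satisfies $v(G)\leq 2d<4\abs A$. By Lemma~\ref{rotate}, some derived cover has an end of out-degree less than $d$ in $G$, a contradiction.

Hence $C$ has at least $2d+1$ vertices. Since $D$ has no path on $2d+2$ vertices, $C$ has exactly $2d+1$ vertices, and no arc of $D$ joins $V(C)$ to another vertex in either direction. Thus $V(C)$ is the component of $D$ containing $v$. It spans at least $d(2d+1)=\binom{2d+1}{2}$ arcs, so it is a tournament with all out-degrees equal to $d$.
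\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
A tournament on $2d+1$ vertices has a Hamilton path, so both outcomes of Theorem~\ref{main} give a path of length $2d$.
\end{proof}

\section{Proof of Lemma~\ref{rotate}}\label{secrotate}

Let $n=v(G)$, and let $d$ be the smallest out-degree of an end of a cover derived from $\PP_0$. We have to show that $n\geq 2d+1$.

Let $\PP$ be a derived cover and let $F$ be a set of ends of $\PP$. Denote by $\CC(\PP,F)$ the family of covers obtained from $\PP$ by rotations whose pivots are not in $F$. The vertices of $F$ are ends of all these covers. Let $Q(\PP,F)$ be the set of vertices outside $F$ that are ends of at least one of them.

\begin{definition}
The pair $(\PP,F)$ is \emph{frozen} if every path of $\PP$ that ends in $F$ has at least four vertices, and there is no arc from $Q(\PP,F)$ to its last three vertices.
\end{definition}

The pair $(\PP_0,\emptyset)$ is frozen. Choose a frozen pair $(\PP,F)$ with $f=\abs F$ as large as possible, and put $\CC=\CC(\PP,F)$ and $Q=Q(\PP,F)$. Since $4f\leq n<4\abs A$, the set $Q$ is not empty.

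Let $T$ consist of the last three vertices of each path of $\PP$ that ends in $F$. No rotation with pivot in $Q$ changes the arc entering a vertex of $T$. Hence the paths ending in $F$ have the same last four vertices in all covers of $\CC$, and $T\cap Q=\emptyset$. Note also that a vertex outside $Q\cup F$ has the same successor in all covers of $\CC$.

\begin{claim}\label{closed}
If $u\in Q$ and $uy$ is an arc with $y\notin A$, then the predecessor of $y$ in $\PP$ belongs to $Q$.
\end{claim}

\begin{proof}
Let $x$ be this predecessor and suppose that $x\notin Q$. Since $x$ has a successor, $x\notin F$. So $xy$ is an arc of every cover in $\CC$. Take $\PP'\in\CC$ in which $u$ is an end. Then $y$ lies on the path ending at $u$, as otherwise the rotation along $uy$ would make $x$ an end. Let $Z$ be the segment of this path from $y$ to $u$. The arc $uy$ closes $Z$ to a cycle, so $Z$ has at least three vertices, and the whole path has at least four.

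Put $F'=F\cup\{u\}$ and $Q'=Q(\PP',F')$, so that $Q'\subseteq Q$. We show that there is no arc from $Q'$ to $Z$. It then follows that $(\PP',F')$ is frozen, contrary to the choice of $F$.

Suppose there is such an arc. Take a shortest sequence of rotations with pivots outside $F'$ that leads from $\PP'$ to a cover in which some end $u'\notin F'$ has an out-neighbour $z\in Z$. None of these rotations changed an arc entering a vertex of $Z$. So $x$ followed by $Z$ is still a final segment of a path, and $u'$ is the end of another path. Rotate along $u'z$. If $z=y$, then $x$ becomes an end. If $z\neq y$, then $u$ and $y$ now lie on different paths, and a further rotation along $uy$ makes $x$ an end. No pivot was in $F$, so $x\in Q$, a contradiction.
\end{proof}

Let $N$ consist of $A$ and the successors in $\PP$ of the vertices of $Q$. By Claim~\ref{closed}, all out-neighbours of vertices of $Q$ lie in $N$. The set $Q$ contains exactly $\abs A-f$ ends of $\PP$, so $\abs N=\abs Q+f$. The $3f$ vertices of $T$ lie neither in $Q$ nor in $N$. Put $Y=Q\cap N$ and $X=N\setminus Q$. Then $\abs{Q\setminus N}=\abs X-f$, and therefore
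\begin{equation}\label{count}
n\geq \abs Y+\abs X+(\abs X-f)+3f=\abs Y+2\abs X+2f.
\end{equation}
There are two cases.

\begin{itemize}
\item[Case 1:] $Y\neq\emptyset$. Since $G$ is oriented, some vertex of $Y$ has at most $(\abs Y-1)/2$ out-neighbours in $Y$. Hence $d\leq(\abs Y-1)/2+\abs X$, and \eqref{count} gives $n\geq 2d+1$.

\item[Case 2:] $Y=\emptyset$. Now $d\leq\abs X$, so $n\geq 2d$. If equality holds, then $f=0$, $V(G)=Q\cup X$, and all arcs from $Q$ to $X$ are present. But each path of $\PP$ starts in $X$ and ends in $Q$, so it contains an arc from $X$ to $Q$. This gives a cycle of length two, a contradiction. \qed
\end{itemize}

\section{Proof of Lemma~\ref{cut}}\label{seccut}

We use two standard results. Here digraphs may have cycles of length two. An ordered pair $(S,T)$ of disjoint vertex sets has \emph{density} $e(S,T)/(\abs S\abs T)$. It is \emph{$\eps$-regular} if every pair of subsets of sizes at least $\eps\abs S$ and $\eps\abs T$ has density within $\eps$ of this value. The first result is the degree form of the regularity lemma for digraphs.

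\begin{theorem}[Alon, Shapira~\cite{AS}, see~\cite{KOT} for this form]\label{reg}
For all $\alpha,\eps\in(0,1)$ there is $M$ such that every digraph $J$ of sufficiently large order $n$ has a spanning subdigraph $J'$ and a vertex partition $V_0,V_1,\dots,V_s$ with $s\leq M$ and the following properties.
\begin{itemize}
\item[i)] $\abs{V_0}\leq\eps n$, and the clusters $V_1,\dots,V_s$ have equal size and span no arcs of $J'$.
\item[ii)] The out-degrees of any vertex in $J$ and in $J'$ differ by at most $(\alpha+\eps)n$.
\item[iii)] Each ordered pair of distinct clusters is $\eps$-regular in $J'$, with density $0$ or at least $\alpha$.
\end{itemize}
\end{theorem}

An $n$-vertex digraph is a \emph{robust $(\nu,\tau)$-outexpander} if for every vertex set $S$ with $\tau n<\abs S<(1-\tau)n$, at least $\abs S+\nu n$ vertices have at least $\nu n$ in-neighbours in $S$.

\begin{theorem}[K\"uhn, Osthus, Treglown~\cite{KOT}]\label{expander}
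For every $\gamma\in(0,1)$ there is $\tau>0$ such that the following holds for every $\nu\in(0,\tau]$ and all sufficiently large $n$. Every $n$-vertex robust $(\nu,\tau)$-outexpander with all in-degrees and out-degrees at least $\gamma n$ has a Hamilton cycle.
\end{theorem}

Suppose that Lemma~\ref{cut} fails for infinitely many $d$, and fix a counterexample $D,C$ for each of them. Asymptotic notation refers to $d\to\infty$ along this sequence. We assume that $d$ is large, and we may pass to subsequences. Let $c=v(G)\leq 2d$. For $v\in V(C)$, let $v^+$ be its successor on $C$, and write $S^+=\{v^+:v\in S\}$. Vertices not on $C$ are called \emph{outer}.

We first find a set $K$ almost all of whose out-going arcs end in $K^+$. We then cut $C$ after most vertices of $K$, and show that the pieces can be joined again after any sequence of rotations.

\subsection{A set with few out-neighbours}

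The first claim uses an observation from~\cite{CK} about disjoint long cycles.

\begin{claim}\label{outer}
We have $c\geq d+2$, and every path of outer vertices has fewer than $d$ vertices.
\end{claim}

\begin{proof}
If all out-neighbours of the last vertex of a path lie on the path, then the earliest of them closes a cycle of length at least $d+2$. Applying this to a longest path gives $c\geq d+2$.

Suppose that a longest path of outer vertices has at least $d$ vertices. If its last vertex has an out-neighbour on $C$, we continue around $C$ and obtain a path on at least $2d+2$ vertices. Otherwise there is a cycle $C'$ of length at least $d+2$ disjoint from $C$. Going around $C'$, along a shortest path from $C'$ to $C$, and around $C$ gives a path on at least $2d+4$ vertices. Both are impossible.
\end{proof}

Fix $\alpha\in(0,1/100]$. A vertex of $C$ is an \emph{exit} if it has at least $\alpha d$ outer out-neighbours. An outer vertex is \emph{terminal} if it has at least $d/10$ out-neighbours on $C$. Colour $V(C)$ with $q=\lceil\sqrt d\,\rceil$ colours, using each colour at most $\lceil c/q\rceil$ times.

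\begin{claim}\label{excursion}
For each exit $x$ there is a path $R_x$ from $x$ to a terminal vertex $w_x$ such that all vertices of $R_x$ other than $x$ are outer, and paths belonging to exits of different colours are disjoint.
\end{claim}

\begin{proof}
By Claim~\ref{outer} and Theorem~\ref{CKthm}, every non-empty set of outer vertices contains a vertex with at most $0.7d$ out-neighbours in that set. Removing such vertices one at a time orders the outer vertices so that each has at least $0.3d$ out-neighbours that are on $C$ or earlier in the order. Thus a non-terminal outer vertex has at least $0.2d$ earlier outer out-neighbours.

Colour the outer vertices independently and uniformly with the $q$ colours. From an exit $x$, move to its latest outer out-neighbour having the colour of $x$. From a non-terminal outer vertex, move to the latest of its earlier out-neighbours having this colour. Stop at the first terminal vertex.

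The event that the walk follows a given route to an outer vertex $w$ depends only on the colours of $w$ and of later vertices. So, given the route so far, the next move is impossible with probability at most $(1-1/q)^{\alpha d}$. By Claim~\ref{outer}, at most $d$ moves are attempted. There are at most $2d$ exits, and $2d^2e^{-\alpha d/q}<1$. Hence for some colouring every walk reaches a terminal vertex.
\end{proof}

Define a digraph $J$ on $V(C)$ as follows. For distinct $u$ and $v$, the pair $uv$ is an arc of $J$ if
\begin{itemize}
\item $u$ is not an exit and $uv^+$ is an arc of $D$, or
\item $u$ is an exit and $w_uv^+$ is an arc of $D$.
\end{itemize}
Every out-degree in $J$ is at least $d/10-1$. Walks in $J$ are a form of the shifted walks used by Kelly, K\"uhn and Osthus~\cite{KKO}.

\begin{claim}\label{few}
For each fixed $k\geq 2$, the digraph $J$ has only $o(c^k)$ closed walks $u_1u_2\dots u_ku_1$ in which $u_1$ is an exit.
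\end{claim}

\begin{proof}
Suppose that, along a subsequence, there are at least $\xi c^k$ such walks for a constant $\xi>0$. Split $C$ into a large constant number of segments of nearly equal size, so that at most $\xi c^k/2$ of all $k$-tuples have two entries in one segment. Then there are distinct segments $I_1,\dots,I_k$ such that $\Omega(c^k)$ of the walks lie in $I_1\times\dots\times I_k$.

We apply the Cauchy--Schwarz inequality once in each coordinate, as in Erd\H{o}s's argument for complete $k$-partite hypergraphs~\cite{Erdos}. This gives $\Omega(c^{2k})$ choices of $a_i,b_i\in I_i$, $1\leq i\leq k$, such that every tuple in $\{a_1,b_1\}\times\dots\times\{a_k,b_k\}$ is one of the walks. Only $O(c^{2k-1}\sqrt d)$ choices have two entries of the same colour. So we may choose the $2k$ vertices with distinct colours, and name them so that $a_i$ precedes $b_i$ on $I_i$. All four arcs from $\{a_i,b_i\}$ to $\{a_{i+1},b_{i+1}\}$ belong to $J$, with indices modulo $k$.

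Deleting the arcs $a_ia_i^+$ and $b_ib_i^+$ splits $C$ into $2k$ pieces. Form a directed multigraph on $\mathbb Z_k$, in which a piece that starts in $\{a_i^+,b_i^+\}$ and ends in $\{a_j,b_j\}$ is an arc from $i$ to $j+1$. All in-degrees and out-degrees equal two. For each $i$, the piece from $a_i^+$ to $b_i$ is an arc from $i$ to $i+1$. So the multigraph is connected and has an Euler tour.

This tour orders the pieces cyclically. If one piece ends at $u$ and the next starts at $v^+$, then $uv$ is an arc of $J$. Join the two pieces by the arc $uv^+$ if $u$ is not an exit, and by $R_u$ followed by $w_uv^+$ if it is. The paths $R_u$ used are disjoint, since the colours are distinct. We obtain a cycle containing $V(C)$ and, as $a_1$ is an exit, at least one outer vertex. This contradicts the choice of $C$.
\end{proof}

\begin{claim}\label{K}
There is a set $K\subseteq V(C)$ with $\abs K\geq d/2$ and $e(K,V(D)\setminus K^+)\leq 10\alpha d^2$.
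\end{claim}

\begin{proof}
Apply Theorem~\ref{reg} to $J$ with $\eps=\alpha/10$, and let $m$ be the size of a cluster. Form the reduced digraph on the clusters, whose arcs are the pairs of positive density in $J'$. Passing to $J'$ and deleting $V_0$ lowers each out-degree by at most $1.2\alpha c\leq2.4\alpha d<d/10-1$. So every cluster has an out-neighbour in the reduced digraph. Take a strong component of the reduced digraph which no arc leaves, and let $K$ be the union of its clusters. Each of these clusters lies on a cycle of the reduced digraph.

Suppose that one of them, $U_1$, contains at least $\alpha m$ exits. Going twice around a cycle gives a closed walk $U_1U_2\dots U_kU_1$ with $4\leq k\leq 2M$. We count closed walks in $J'$ that follow it. By regularity, there are at least $(\alpha-2\eps)m$ exits $u_1\in U_1$ with at least $(\alpha-\eps)m$ out-neighbours in $U_2$ and at least $(\alpha-\eps)m$ in-neighbours in $U_k$. For $i=2,\dots,k-2$ in turn, there are at least $(\alpha-2\eps)m$ out-neighbours $u_i\in U_i$ of $u_{i-1}$ with at least $(\alpha-\eps)m$ out-neighbours in $U_{i+1}$. Finally, at least $(\alpha-\eps)^3m^2$ arcs go from the out-neighbours of $u_{k-2}$ in $U_{k-1}$ to the in-neighbours of $u_1$ in $U_k$. This gives $\Omega(c^k)$ closed walks starting at an exit, contrary to Claim~\ref{few}.

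So fewer than $\alpha\abs K$ vertices of $K$ are exits. Any other vertex of $K$ has out-degree at least $(1-\alpha)d-1$ in $J$, and all but $2.4\alpha d$ of these out-neighbours lie in $K$. Hence in $D$ it has at least $(1-4\alpha)d$ out-neighbours in $K^+$. It follows that $\abs K\geq d/2$ and $e(K,V(D)\setminus K^+)\leq 5\alpha d\abs K\leq 10\alpha d^2$.
\end{proof}

\subsection{Cutting the cycle}

\begin{definition}
A pair $(U,N)$ of subsets of $V(C)$, given for each $d$ in the sequence or in a subsequence, is \emph{tight} if
\[
\abs U=\Omega(d),\qquad \abs N\leq\abs U+o(d),\qquad e(U,V(D)\setminus N)=o(d^2).
\]
\end{definition}

Claim~\ref{K} holds for every fixed $\alpha$ once $d$ is large. Letting $\alpha$ tend to zero slowly, we obtain a tight pair $(K,K^+)$.

\begin{claim}\label{tight}
Let $(U,N)$ be tight, and put $Y=U\cap N$ and $X=N\setminus U$.
\begin{itemize}
\item[i)] Both $\abs U$ and $\abs N$ equal $d+\abs Y/2+o(d)$, and $\abs{V(C)\setminus(U\cup N)}=o(d)$.
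\item[ii)] $e(Y)=\abs Y^2/2-o(d^2)$ and $e(Y,X)=\abs Y\abs X-o(d^2)$.
\item[iii)] If $(U',N')$ is also tight, with $U\subseteq U'$ and $N\subseteq N'$, then $\abs{U'\setminus U}=o(d)$.
\end{itemize}
\end{claim}

\begin{proof}
It is enough to consider subsequences on which $\abs Y/d$ converges. Counting the arcs that start in $Y$ gives
\begin{equation}\label{Ycount}
d\abs Y-o(d^2)\leq e(Y)+e(Y,X)\leq\abs Y\left(\abs Y/2+\abs X\right).
\end{equation}
If the limit of $\abs Y/d$ is positive, then \eqref{Ycount} gives $\abs Y+2\abs X\geq 2d-o(d)$. If the limit is zero, the same bound follows from $d\abs U-o(d^2)\leq\abs U\abs N$. Since $\abs{U\setminus N}\geq\abs X-o(d)$, we have
\[
2d\geq c\geq\abs{U\cup N}=\abs Y+\abs X+\abs{U\setminus N}\geq\abs Y+2\abs X-o(d)\geq 2d-o(d).
\]
So each of these inequalities is an equality up to $o(d)$, which gives i). The two sides of \eqref{Ycount} now differ by $o(d^2)$, which gives ii).

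For iii), let $Z=(N'\setminus N)\cap U$. As $Z\subseteq U'\cap N'$, part ii) for $(U',N')$ gives $e(Z)=\abs Z^2/2-o(d^2)$. Every arc inside $Z$ goes from $U$ to a vertex outside $N$, so $e(Z)=o(d^2)$. Thus $\abs Z=o(d)$. By i) we get $\abs{N'\setminus N}=o(d)$, and then $\abs{U'\setminus U}=o(d)$.
\end{proof}

Pass to a subsequence on which $\abs{K\cap K^+}/d$ tends to a limit $\lambda\in[0,2]$. Put $\eta=\lambda/10$ if $\lambda>0$, and $\eta=1/10$ if $\lambda=0$.

\begin{claim}\label{AB}
There is $B\subseteq K$ with $\abs{K\setminus B}=o(d)$ such that, for $A=B^+$, every vertex of $A$ has at least $2\eta d$ in-neighbours in $B$, and every vertex of $B$ has at least $\eta d$ out-neighbours in $A$.
\end{claim}

\begin{proof}
We say that almost all vertices of a set have a property if all but $o(d)$ of them do. Almost all vertices of $K$ have $d-o(d)$ out-neighbours in $K^+$. We show that almost all vertices of $K^+$ have at least $3\eta d$ in-neighbours in $K$.

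If $\lambda=0$, then $\abs K=d+o(d)$, so $e(K,K^+)=\abs K\abs{K^+}-o(d^2)$ and the statement follows. Suppose $\lambda>0$, and let $Y=K\cap K^+$ and $X=K^+\setminus K$. By Claim~\ref{tight} ii), almost all vertices of $X$ have $\abs Y-o(d)$ in-neighbours in $Y$. Almost all vertices of $Y$ have at least $d-\abs X-o(d)=\abs Y/2-o(d)$ out-neighbours in $Y$. The average is at most $\abs Y/2$, so almost all have $\abs Y/2+o(d)$. By Claim~\ref{tight} ii) again, almost all have $\abs Y/2-o(d)=5\eta d-o(d)$ in-neighbours in $Y$.

Now let $B$ consist of those $v\in K$ such that $v$ has at least $d/2$ out-neighbours in $K^+$ and $v^+$ has at least $3\eta d$ in-neighbours in $K$. Then $\abs{K\setminus B}=o(d)$, and both degree conditions follow, since $\eta\leq1/5$.
\end{proof}

The pair $(B,A)$ is tight, and
\begin{equation}\label{sizes}
\abs A=\abs B=(1+\lambda/2+o(1))d,\qquad \abs{A\cap B}=(\lambda+o(1))d.
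\end{equation}
Let $\PP_0$ be the $A$-cover of $G$ obtained from $C$ by deleting the arcs $vv^+$ with $v\in B$. Its set of ends is $B$. We will show that $\PP_0$ satisfies the conclusion of Lemma~\ref{cut}.

\subsection{Joining the pieces}

Call a vertex of $D$ \emph{good} if it has at least $\eta d$ out-neighbours in $A$. All vertices of $B$ are good.

\begin{claim}\label{link}
There is a constant $\mu\in(0,\eta/2]$ with the following property. Let $\PP$ be an $A$-system in $D$ with vertex set $W$ and with at most $\mu d$ ends outside $B$. If all its ends are good, then $D$ has a cycle with vertex set $W$. If all but one are good, then $D$ has a path with vertex set $W$.
\end{claim}

\begin{proof}
Let $n=\abs A$, so that $d/2<n\leq 2d$. Take $\tau$ from Theorem~\ref{expander} for $\gamma=\eta/3$. For $U\subseteq B$, let $N_\nu(U)$ be the set of vertices of $A$ with at least $3\nu n$ in-neighbours in $U$. We first show that there is a constant $\nu\in(0,\tau/2]$ such that, for large $d$,
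\begin{equation}\label{expand}
\abs{N_\nu(U)}\geq\abs U+3\nu n\qquad\text{whenever } U\subseteq B \text{ and } \tau n/2\leq\abs U\leq(1-\tau)n.
\end{equation}
Otherwise, along a subsequence, there are sets $U$ violating \eqref{expand} with $\nu=o(1)$. At most $3\nu n^2$ arcs go from $U$ to $A\setminus N_\nu(U)$, so $(U,N_\nu(U))$ is tight. Claim~\ref{tight} iii) gives $\abs{B\setminus U}=o(d)$, a contradiction.

Put $\mu=\min\{\eta,\nu\}/2$. Define a digraph $\Gamma$ whose vertices are the $n$ paths of $\PP$. For $P\neq P'$, it has an arc from $P$ to $P'$ when $D$ has an arc from the last vertex of $P$ to the first vertex of $P'$. If one end is not good, add all arcs from its path to the other paths. All but at most $\mu d$ vertices of $B$ are ends of $\PP$. So by Claim~\ref{AB}, all in-degrees and out-degrees of $\Gamma$ are at least $\eta d-1\geq\eta n/3$.

Let $S$ be a set of paths with $\tau n<\abs S<(1-\tau)n$, and let $U$ be the set of their ends that lie in $B$. Then $\abs U\geq\abs S-\nu n\geq\tau n/2$. By \eqref{expand}, at least $\abs S+2\nu n$ paths have at least $3\nu n-1$ in-neighbours in $S$. Hence $\Gamma$ is a robust $(\nu,\tau)$-outexpander, and it has a Hamilton cycle by Theorem~\ref{expander}. If all ends are good, this gives the required cycle. Otherwise we omit the arc leaving the exceptional path and obtain the required path.
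\end{proof}

\begin{claim}\label{end}
Let $\PP$ be an $A$-cover of $G$ with at most $\mu d-1$ ends outside $B$. Let $v$ be an end of $\PP$, and suppose that all other ends are good. Then $v$ is good and has out-degree $d$ in $G$.
\end{claim}

\begin{proof}
Consider the $A$-systems in $D$ that contain all vertices of $C$, and whose ends are the ends of $\PP$ other than $v$ together with one further vertex. The cover $\PP$ is one of them. Choose any such system $\PP'$ with the largest possible vertex set $W$, and let $v'$ be its further end. By Claim~\ref{link} we have $\abs W\leq 2d+1$. By maximality, all out-neighbours of $v'$ lie in $W$.

It suffices to prove that $v'$ is good. Indeed, Claim~\ref{link} then gives a cycle with vertex set $W$, so $W=V(C)$. Hence we could have chosen $\PP'=\PP$ and $v'=v$.

Suppose that $v'$ is not good. Then it has more than $(1-\eta)d$ out-neighbours in $W\setminus A$, so $\abs A\leq(1+\eta)d+1$. By \eqref{sizes} and the choice of $\eta$, this forces $\lambda=0$ and $\eta=1/10$. Thus
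\[
\abs A=d+o(d),\qquad\abs{A\cap B}=o(d),\qquad\abs{W\setminus(A\cup B)}=o(d),\qquad e(B,A)=\abs B\abs A-o(d^2).
\]
Since $D$ is oriented, it follows that $e(A,W\setminus A)=o(d^2)$. These error terms do not depend on $\PP$ or $\PP'$.

A one-vertex path of $\PP'$ has its end in $A$, so there are at most $\mu d+o(d)\leq(0.05+o(1))d$ such paths. Every other path has its second vertex in $W\setminus A$, and at most $(0.1+o(1))d$ vertices of $W\setminus A$ are not out-neighbours of $v'$. Hence there is a set $S\subseteq A$ with $\abs S\geq 0.8d$ such that the path starting at any $x\in S$ avoids $v'$ and has an out-neighbour of $v'$ as its second vertex. Now
\[
e(S,W)\leq\abs S\left(\abs A-\abs S/2\right)+o(d^2)<d\abs S,
\]
so some $x\in S$ has an out-neighbour $w\notin W$. Rotate along the arc from $v'$ to the successor of $x$, and then extend the one-vertex path $x$ by $w$. In the new system $w$ replaces $v'$ as an end. This contradicts the maximality of $W$.
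\end{proof}

A rotation creates only one new end. So, by induction, Claim~\ref{end} applies to every end along a sequence of rotations starting at $\PP_0$, provided that each cover in the sequence has at most $\mu d-1$ ends outside $B$. The last claim shows that this condition always holds.

\begin{claim}\label{new}
Fewer than $\mu d/2$ vertices outside $B$ are ends of covers derived from $\PP_0$.
\end{claim}

\begin{proof}
Suppose that this fails along a subsequence. List the derived covers, starting with $\PP_0$, so that each later one is obtained from an earlier one by a rotation. Take the shortest initial part of the list whose set $Q$ of ends satisfies $\abs{Q\setminus B}=\lceil\mu d/2\rceil$. By Claim~\ref{end}, every vertex of $Q$ is good and has out-degree $d$ in $G$. In each of these covers, every vertex $x\notin Q$ still has successor $x^+$.

Let $X_0=Q\cap(A\setminus B)$. By Claim~\ref{tight} i), we have $\abs{X_0}\geq\mu d/2-o(d)$. Let $X_1$ be the set of vertices $x_j$ for which there is a sequence $x_0,x_1,\dots,x_j$ in $A\setminus B$, with $j\geq 0$, such that $x_0\in X_0$ and $x_{i-1}x_i^+$ is an arc of $D$ for $1\leq i\leq j$.

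We show that every vertex of $X_1$ has out-degree $d$ in $G$. In a shortest sequence leading to it, the vertices are distinct and $x_1,\dots,x_j\notin Q$. Start with one of the chosen covers in which $x_0$ is an end. As $x_0\in A$, it forms a one-vertex path. Rotate along $x_0x_1^+$, then along $x_1x_2^+$, and so on. Each step is a valid rotation, because $x_{i-1}$ is a one-vertex path at that moment and $x_i$ still has successor $x_i^+$. It makes $x_i$ a one-vertex path and leaves the other ends unchanged. All these covers have at most $\lceil\mu d/2\rceil$ ends outside $B$, so Claim~\ref{end} applies to $x_j$.

Let $y^+\in V(C)$ be an out-neighbour of a vertex of $X_1$. If $y\in B$, then $y^+\in A$. If $y\in A\setminus B$, then $y\in X_1$. By Claim~\ref{tight} i), there are only $o(d)$ other possibilities for $y$. Hence the pair $(B\cup X_1,A\cup X_1^+)$ is tight. Claim~\ref{tight} iii) gives $\abs{X_1}=o(d)$, which is impossible since $X_0\subseteq X_1$.
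\end{proof}

By Claims~\ref{end} and~\ref{new}, every end of every cover derived from $\PP_0$ has out-degree $d$ in $G$. Also $\abs A>d/2$ by \eqref{sizes}. So for large $d$ in our subsequence the pair $D,C$ is not a counterexample. This contradiction proves Lemma~\ref{cut}. \qed

\begin{thebibliography}{99}

\bibitem{AS} N. Alon and A. Shapira, Testing subgraphs in directed graphs, \emph{J. Comput. System Sci.} 69 (2004), 354--382.

\bibitem{BM} Y. Bai and Y. Manoussakis, On the number of vertex-disjoint cycles in digraphs, \emph{SIAM J. Discrete Math.} 33 (2019), 2444--2451.

\bibitem{CK} Y. Cheng and P. Keevash, On the length of directed paths in digraphs, \emph{SIAM J. Discrete Math.} 38 (2024).

\bibitem{Dirac} G. A. Dirac, Some theorems on abstract graphs, \emph{Proc. London Math. Soc.} (3) 2 (1952), 69--81.

\bibitem{Erdos} P. Erd\H{o}s, On extremal problems of graphs and generalized graphs, \emph{Israel J. Math.} 2 (1964), 183--190.

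\bibitem{GM} T. Gallai and A. N. Milgram, Verallgemeinerung eines graphentheoretischen Satzes von R\'edei, \emph{Acta Sci. Math. (Szeged)} 21 (1960), 181--186.

\bibitem{GLSZ} E. Gy\H{o}ri, N. Lemons, N. Salia and O. Zamora, The structure of hypergraphs without long Berge cycles, \emph{J. Combin. Theory Ser. B} 148 (2021), 239--250.

\bibitem{Jackson} B. Jackson, Long paths and cycles in oriented graphs, \emph{J. Graph Theory} 5 (1981), 145--157.

\bibitem{KKO} L. Kelly, D. K\"uhn and D. Osthus, A Dirac-type result on Hamilton cycles in oriented graphs, \emph{Combin. Probab. Comput.} 17 (2008), 689--709.

\bibitem{KOT} D. K\"uhn, D. Osthus and A. Treglown, Hamiltonian degree sequences in digraphs, \emph{J. Combin. Theory Ser. B} 100 (2010), 367--380.

\bibitem{MV} D. Mubayi and J. Verstraete, Erd\H{o}s--S\'os for digraphs, arXiv:2609.10987 (2026).

\bibitem{Posa} L. P\'osa, Hamiltonian circuits in random graphs, \emph{Discrete Math.} 14 (1976), 359--364.

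\bibitem{RS} O. Riordan and A. Scott, A short proof of the Erd\H{o}s--S\'os Conjecture, arXiv:2609.15893 (2026).

\bibitem{Sullivan} B. D. Sullivan, A summary of problems and results related to the Caccetta--H\"aggkvist conjecture, arXiv:math/0605646 (2006).

\end{thebibliography}

\end{document}
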